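\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\uu}{\mathbf u}
\newcommand{\ww}{\mathbf w}
\newcommand{\Sym}{\operatorname{Sym}}

\title{The geometry and classification of graph norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A graph $H$ is weakly norming if $\|W\|_{r(H)}:=t(H,|W|)^{1/e(H)}$ is a norm on symmetric functions of two variables, and (semi-)norming if $|t(H,W)|^{1/e(H)}$ is a (semi-)norm. Garbe, Hladk\'y and Lee showed that $\|\cdot\|_{r(H)}$ is never uniformly convex or uniformly smooth, and reduced the study of these graphs to the connected case.

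We strengthen both results. Firstly, we compute the moduli of convexity and smoothness of $\|\cdot\|_{r(H)}$ exactly. Unless $H$ is a forest, the norm is strictly convex and $H$ has the step forcing property. Secondly, we answer Lov\'asz's question of which graphs define norms. The weakly norming graphs are exactly the reflection graphs, which proves a conjecture of Conlon and Lee. We also characterise the (semi-)norming graphs, for which the conjectured answer needs a parity correction.
\end{abstract}

\maketitle

\section{Introduction}

Among large graphs of a given edge density, the quasirandom ones have asymptotically the fewest four-cycles~\cite{CGW}. The fourth root of the four-cycle density is in fact a norm, and Lov\'asz asked which other graphs behave in this way (see~\cite[Section~14.1]{Lov}). Hatami~\cite{Hat} began the study of this question, and Conlon and Lee~\cite{CL} constructed a large family of examples from finite reflection groups. Much less has been known in the opposite direction. Particular families were excluded by Kr\'al', Martins, Pach and Wrochna~\cite{KMPW}, by Lee and Sch\"ulke~\cite{LSch} and by Lee and Sidorenko~\cite{LSid}. Garbe, Hladk\'y and Lee~\cite{GHL} reduced the question to connected graphs, and Sidorenko~\cite{Sid} proved that edge-transitivity is necessary.

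We work in the setting of~\cite{GHL}. Graphs are finite and simple, with at least one edge and no isolated vertices. Fix an atomless standard probability space $\Omega$, and let $\W$ be the space of \emph{kernels}, that is, bounded symmetric measurable functions $\Omega^2\to\mathbb R$. A \emph{graphon} is a kernel with values in $[0,1]$. Put
\[
t(H,W):=\int_{\Omega^{V(H)}}\prod_{uv\in E(H)}W(x_u,x_v),\qquad
\|W\|_\square:=\sup_{X,Y\subseteq\Omega}\Big|\int_{X\times Y}W\Big|.
\]
The graph $H$ is \emph{(semi-)norming} if $\|W\|_H:=|t(H,W)|^{1/e(H)}$ is a (semi-)norm on $\W$, and \emph{weakly norming} if $\|W\|_{r(H)}:=t(H,|W|)^{1/e(H)}$ is a norm on $\W$. Seminorming graphs are weakly norming, and weakly norming graphs are bipartite~\cite{Hat}. We write $\W_{r(H)}$ for the space of all symmetric measurable $W$ with $\|W\|_{r(H)}<\infty$.

\medskip

Our first result concerns the moduli of convexity $\mathfrak d$ and of smoothness $\mathfrak s$ of $\W_{r(H)}$, whose definitions are recalled in Section~\ref{sec:moduli}. In response to a question of Hatami, it was shown in~\cite{GHL} that $\mathfrak d(\varepsilon)=0$ and $\mathfrak s(\varepsilon)\ge\varepsilon/2$ for $0<\varepsilon<1$. We determine both functions on their whole domains.

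\begin{theorem}\label{thm:moduli}
Let $H$ be a weakly norming graph.
\begin{enumerate}[label=(\alph*)]
\item We have $\mathfrak s(\varepsilon)=\varepsilon$ for all $\varepsilon>0$, and $\mathfrak d(\varepsilon)=0$ for $0<\varepsilon<2$.
\item If $H$ is a forest, then $\mathfrak d(2)=0$. Otherwise $\W_{r(H)}$ is strictly convex and $\mathfrak d(2)=1$.
\item If $H$ is not a forest, then there are $c,q>0$ such that all non-negative $U,V$ in the unit ball of $\W_{r(H)}$ satisfy
\[
\Big\|\frac{U+V}2\Big\|_{r(H)}\le 1-c\,\|U-V\|_\square^{\,q}.
\]
\end{enumerate}
\end{theorem}

Part~(a) is an easy refinement of the random construction in~\cite{GHL}. Part~(c) says that, for non-negative functions, uniform convexity returns once distance is measured in the cut norm.

This has a consequence for quasirandomness. For a finite partition $\mathcal P$ of $\Omega$, let $W_{\mathcal P}$ be obtained by averaging $W$ over the cells of $\mathcal P\times\mathcal P$. Following~\cite{KMPW}, call $H$ \emph{step forcing} if $t(H,W)>t(H,W_{\mathcal P})$ for every graphon $W\ne W_{\mathcal P}$. Dole\v zal, Greb\'ik, Hladk\'y, Rocha and Rozho\v n~\cite{DGHRR} proved that norming graphs are step forcing. Their proof rests on uniform convexity and so, as pointed out in~\cite{GHL}, does not extend to weakly norming graphs. The conclusion nevertheless does.

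\begin{corollary}\label{cor:step}
Every weakly norming graph $H$ other than a forest is step forcing. Moreover, there are $c,q>0$ such that $t(H,W)\ge t(H,W_{\mathcal P})+c\|W-W_{\mathcal P}\|_\square^q$ for all graphons $W$ and all $\mathcal P$.
\end{corollary}

Our second result concerns the graphs themselves. By~\cite[Theorem~1.2]{GHL}, a graph is weakly norming, seminorming or norming exactly when it is a disjoint union of copies of one connected graph with the same property. We identify the graphs that occur, using three notions from~\cite{CL}.

Let $G$ be a finite reflection group with simple reflections $S$, let $S_1,S_2\subseteq S$, and put $G_i=\langle S_i\rangle$. The associated \emph{reflection graph} has sides $G/G_1$ and $G/G_2$, with $gG_1$ adjacent to $gG_2$ for each $g\in G$. A \emph{cut involution} of $H$ is an automorphism $\tau$ with $\tau^2=1$, together with a partition $V(H)=L\sqcup F\sqcup R$ such that $F$ is the fixed set of $\tau$, $\tau L=R$, and no edge joins $L$ to $R$. We allow $\tau=1$. A cut involution is \emph{stable} if $F$ is independent. Finally, two vertices are \emph{twins} if they have the same neighbourhood.

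\begin{theorem}\label{thm:class}
Let $H$ be a graph.
\begin{enumerate}[label=(\alph*)]
\item $H$ is weakly norming if and only if it is a reflection graph. For connected $H$, this holds if and only if $H$ is bipartite and edge-transitive under the group generated by its cut involutions.
\item A connected graph $H$ is seminorming if and only if it is bipartite, it is edge-transitive under the group generated by its stable involutions, and each of its twin classes has size one or even size. It is norming if and only if, in addition, it is not a star.
\end{enumerate}
\end{theorem}

That reflection graphs are weakly norming is the main theorem of Conlon and Lee~\cite[Theorem~1.2]{CL}. The other implications in~(a) prove their conjectured characterisation of weakly norming graphs~\cite[Conjecture~6.3]{CL}. They made the parallel conjecture for seminorming graphs, without the condition on twins. Part~(b) proves its `only if' half, and we show in Section~\ref{sec:concl} that its `if' half is false. The last sentence of~(b) is known~\cite[Theorem~4.1]{LSid}.

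\section{Moduli of convexity and smoothness}\label{sec:moduli}

In this section we deduce Theorem~\ref{thm:moduli} from Theorem~\ref{thm:class}(a), whose proof in Section~\ref{sec:class} does not depend on it. The moduli of a normed space are
\begin{align*}
\mathfrak d(\varepsilon)&:=\inf\big\{1-\tfrac12\|x+y\|:\ \|x\|=\|y\|=1,\ \|x-y\|\ge\varepsilon\big\},&&0<\varepsilon\le2,\\
\mathfrak s(\varepsilon)&:=\sup\big\{\tfrac12\|x+y\|+\tfrac12\|x-y\|-1:\ \|x\|=1,\ \|y\|=\varepsilon\big\},&&\varepsilon>0.
\end{align*}
For a family $\ww=(W_e)_{e\in E(H)}$, define $t(H,\ww)$ in the same way as $t(H,W)$, but with $W_e$ on the edge $e$.

\begin{lemma}[{Hatami~\cite[Theorem~2.8]{Hat}}]\label{lem:holder}
A graph $H$ is weakly norming if and only if $t(H,\ww)\le\prod_e\|W_e\|_{r(H)}$ for all families of non-negative kernels. It is seminorming if and only if $|t(H,\ww)|\le\prod_e\|W_e\|_H$ for all families of kernels.
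\end{lemma}

The first inequality extends to unbounded functions by monotone convergence. With the AM--GM inequality it gives, for non-negative $W_e$,
\begin{equation}\label{eq:amgm}
t(H,\ww)\le\frac1{e(H)}\sum_{e\in E(H)}t(H,W_e).
\end{equation}

We use the following standard facts about a finite reflection group $G$; see~\cite[Sections~1.5, 1.9, 1.12 and~1.14]{Hum}. A \emph{mirror} is the fixed hyperplane of a reflection in $G$.
\begin{enumerate}[label=(R\arabic*)]
\item A generating set of reflections that is closed under conjugation contains all reflections of $G$. Every reflection is conjugate to a simple one.
\item Each closed chamber meets each orbit exactly once.
\item The stabiliser of a point is generated by the reflections that fix it. For a point of the closed fundamental chamber, the simple ones suffice.
\item $G$ is presented by the simple reflections and the relations $(ss')^k=1$, where $k$ is the order of $ss'$.
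\end{enumerate}
Note also that two points which no mirror strictly separates lie in a common closed chamber, namely any one containing their midpoint.

A \emph{fold towards} a point $o$ is given by a mirror not containing $o$. It reflects the open half-space not containing $o$ and fixes all other points. The next lemma is a variant of the percolation argument of~\cite{CL}. It will matter that $o$ lies on none of the mirrors used.

\begin{lemma}\label{lem:fold}
Some composition of folds towards $o$ maps the whole orbit $Go$ to $o$.
\end{lemma}

\begin{proof}
Choose a composition $\pi$ minimising $\sum_{v\in Go}|\pi v-o|^2$. If $\pi v\ne o$ for some $v$, then by~(R2) a mirror strictly separates $\pi v$ from $o$. The corresponding fold brings $\pi v$ closer to $o$ and takes no point further away, a contradiction.
\end{proof}

To apply this to a reflection graph, take points $p_1,p_2$ of the closed fundamental chamber with stabilisers $G_1,G_2$. Place the vertex $gG_i$ at $gp_i$, and the edge $\{gG_1,gG_2\}$ at $g(p_1+p_2)$. By~(R3) the stabiliser of $p_1+p_2$ is $G_1\cap G_2$, so the edges are identified with an orbit. No mirror strictly separates adjacent vertices. Hence each reflection is a cut involution, where $L$ and $R$ consist of the vertices strictly on the two sides of its mirror. An edge lies on the mirror exactly when both its ends do.

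\begin{proposition}\label{prop:clarkson}
Let $H$ be a connected reflection graph other than a star. There is $q$ such that all non-negative $U,V\in\W_{r(H)}$ with $\|(U+V)/2\|_{r(H)}\le1$ satisfy
\[
\Delta:=\frac{t(H,U)+t(H,V)}2-t\Big(H,\frac{U+V}2\Big)\ge\Big\|\frac{U-V}2\Big\|_\square^{\,q}.
\]
\end{proposition}

\begin{proof}
Put $W=(U+V)/2$ and $D=(U-V)/2$, so that $|D|\le W$. For $J\subseteq E(H)$, let $\Phi_J$ be the density of $H$ with $D$ on the edges of $J$ and $W$ on the others. By~\eqref{eq:amgm},
\[
\rho(s):=\frac1{e(H)}\sum_e t(H,W+s_eD)-\sum_J\Phi_J\prod_{e\in J}s_e\ge0
\qquad\text{for all }s\in\{\pm1\}^{E(H)}.
\]
The mean of $\rho$ is $\Delta$. If $|J|\ge2$, the mean of $\rho(s)\prod_{e\in J}s_e$ is $-\Phi_J$. Therefore
\begin{equation}\label{eq:fourier}
|\Phi_J|\le\Delta\qquad\text{whenever }|J|\ge2.
\end{equation}

Orient the edges from $G/G_1$ to $G/G_2$. Consider families $\uu=(u_f)_{f\in E(H)}$ in which each $u_f$ is $D$, $W$, or a $\{0,1\}$-valued function that need not be symmetric. Put $\bar u_f=W$ if $u_f=D$, and $\bar u_f=u_f$ otherwise. Given a fold $\pi$, define $\uu^\pi$ by placing $\bar u_f$ on each edge $f$ of the mirror and $u_{\pi f}$ on each other edge $f$.

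Let $L$ be the side that $\pi$ fixes. Integrating out the variables in $L$ and in $R$ gives $t(H,\uu)=\int hg_Lg_R$, where $h$ is the product of the $u_f$ over the edges of the mirror. Let $\bar h\ge|h|$ be the corresponding product of the $\bar u_f$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cs}
t(H,\uu)^2\le\int\bar hg_L^2\int\bar hg_R^2\le t(H,\uu^\pi).
\end{equation}
Indeed, the first integral is $t(H,\uu^\pi)$. The second is at most $1$ by Lemma~\ref{lem:holder}, as each function in it is bounded in absolute value by $W$ or by $1$.

Since $H$ is connected, biregular and not a star, its minimum degree is at least two. Fix an edge $e_0$ and sets $X,Y\subseteq\Omega$. Put $D$ on $e_0$, the function $\mathbf 1_X(x)$ on another edge at the tail of $e_0$, the function $\mathbf 1_Y(y)$ on another edge at its head, and $1$ elsewhere. This family has $t(H,\uu)=\int_{X\times Y}D$.

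By Lemma~\ref{lem:fold}, there are folds $\pi_1,\dots,\pi_k$ towards $e_0$ such that $\pi_1\circ\dots\circ\pi_k$ maps every edge to $e_0$. Apply~\eqref{eq:cs} with $\pi_1,\dots,\pi_k$ in this order. In the final family every edge carries $D$ or $W$. The edge $e_0$ is never on the mirror, so it still carries $D$, and so does its image under the last reflection. Hence $|\int_{X\times Y}D|^{2^k}\le\Phi_J$ for some $J$ with $|J|\ge2$, and~\eqref{eq:fourier} gives the claim with $q=2^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moduli}]
By~\cite[Theorem~1.2]{GHL}, $H$ defines the same norm $\|\cdot\|$ as each of its components. So we may assume that $H$ is connected. By Theorem~\ref{thm:class}(a) it is a reflection graph, and it is a forest only if it is a star.

(a) Take $\{0,1\}$-valued graphons $U_n$ with $\|U_n-\frac12\|_\square\to0$, and put $V_n=1-U_n$. For real $\alpha,\beta$, the function $|\alpha U_n+\beta V_n|=|\alpha|U_n+|\beta|V_n$ tends to the constant $(|\alpha|+|\beta|)/2$ in the cut norm. Homomorphism densities of uniformly bounded kernels are continuous in the cut norm~\cite[Section~10.5]{Lov}. Thus $x_n=U_n/\|U_n\|$ and $y_n=V_n/\|V_n\|$ satisfy $\|x_n\pm\varepsilon y_n\|\to1+\varepsilon$ for every $\varepsilon>0$. This gives $\mathfrak s(\varepsilon)\ge\varepsilon$, and the triangle inequality gives the reverse bound. Since $\|x_n\pm y_n\|\to2$, the modulus $\mathfrak d$ vanishes on $(0,2)$.

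(c) Put $s=\|(U+V)/2\|\le1$. Then $\Delta\le1-s^{e(H)}\le e(H)(1-s)$, and Proposition~\ref{prop:clarkson} applies.

(b) If $H$ is a star, then $t(H,W)$ is a moment of the degree function $d_W(x)=\int W(x,y)\,dy$. Take a $\{0,1\}$-valued graphon $U$ with $d_U\equiv\frac12$. Then $x=2U$ and $y=2-2U$ are unit vectors with $\|x\pm y\|=2$, so $\mathfrak d(2)=0$.

Otherwise, let $x,y$ be unit vectors with $\|x+y\|=2$. Then $\||x|+|y|\|=2$, so $|x|=|y|$ by~(c). The function $Z=|x|-|x+y|/2$ is non-negative, and
\[
1=t(H,|x|)\ge t(H,|x+y|/2)+t(H,Z)=1+t(H,Z).
\]
Thus $Z=0$ and $x=y$, which is strict convexity. It follows that unit vectors at distance $2$ are opposite, so $\mathfrak d(2)=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:step}]
Suppose first that $H$ is connected. Weakly norming graphs satisfy $t(H,M)\ge t(H,M_{\mathcal P})$ for all graphons $M$ (see~\cite[Proposition~14.13]{Lov}). For $M=(W+W_{\mathcal P})/2$ we have $M_{\mathcal P}=W_{\mathcal P}$. Proposition~\ref{prop:clarkson} therefore gives
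\[
t(H,W)-t(H,W_{\mathcal P})\ge t(H,W)+t(H,W_{\mathcal P})-2t(H,M)\ge2\,\big\|\tfrac12(W-W_{\mathcal P})\big\|_\square^{\,q}.
\]
If $H$ has $k$ components, they are isomorphic, and we use $\alpha^k-\beta^k\ge(\alpha-\beta)^k$ for $\alpha\ge\beta\ge0$.
\end{proof}

\section{Connected (semi-)norming and weakly norming graphs}\label{sec:class}

The proof of Theorem~\ref{thm:class} has three stages. Expanding~\eqref{eq:amgm} to second order shows that a certain quadratic form is non-negative. We prove that such a form can only arise from a cut involution. We then realise the cut involutions as Euclidean reflections. The first stage builds on Sidorenko's first-order expansion~\cite{Sid} and on the positive semidefiniteness tests of~\cite{KMPW,LSch}. Our use of tensor powers follows~\cite{Hat}.

\begin{definition}
A \emph{test} consists of a finite set $I$, a real symmetric matrix $w$ indexed by $I$, and a function $T\colon I^k\to\mathbb R$. The \emph{weight} of a map $\phi\colon V(H)\to I$ is $w(\phi):=\prod_{uv\in E(H)}w(\phi u,\phi v)$. For $k$-tuples $\x,\y$ of vertices of $H$, put
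\[
Q_{\x,\y}(w,T):=\sum_{\phi\colon V(H)\to I}T(\phi\x)\,T(\phi\y)\,w(\phi).
\]
A pair $(\x,\y)$ of injective tuples is \emph{positive} if $Q_{\x,\y}\ge0$ on all tests with $w\ge0$ entrywise. It is \emph{strongly positive} if $Q_{\x,\y}\ge0$ on all tests.
\end{definition}

These forms are multiplicative: $Q_{\x,\y}(w\otimes w',T\otimes T')=Q_{\x,\y}(w,T)\,Q_{\x,\y}(w',T')$. This lets us pass from a sum to one of its terms.

\begin{lemma}\label{lem:extract}
Let $P$ be a set of pairs of $k$-tuples that includes a pair of injective tuples. If $\sum_{p\in P}Q_p\ge0$ on all tests with $w\ge0$, then $P$ contains a positive pair. If this holds on all tests, then $P$ contains a strongly positive pair.
\end{lemma}

\begin{proof}
First tensor with the test in which $I=V(H)$, $w\equiv1$ and $T$ is the indicator of the injective tuples. This gives $\sum_{p\in P'}c_pQ_p\ge0$, where $P'\subseteq P$ consists of the pairs of injective tuples and every $c_p$ is positive.

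A test can be padded with zeros without changing any $Q_p$. So on a large enough set $I_0$, the distinct functionals among the $Q_p$ are distinct polynomials in the entries of the test. Choose $(w_0,T_0)$ with positive entries on which they take distinct values, and let $p\in P'$ attain the largest value $\mu>0$. Apply the inequality to $(w\otimes w_0^{\otimes n},T\otimes T_0^{\otimes n})$, divide by $\mu^n$, and let $n\to\infty$. The limit is a positive multiple of $Q_p(w,T)$.
\end{proof}

The next lemma is the main step. It grows a positive pair, one vertex at a time, into a symmetry of the whole graph.

\begin{lemma}\label{lem:extend}
Every (strongly) positive pair extends to a (strongly) positive pair $(\x,\y)$ with the following property. Exchanging $x_i$ with $y_i$ for all $i$, and fixing all other vertices, is a cut involution with $L=\{x_i:x_i\ne y_i\}$. Moreover, every neighbour of a vertex of $L$ occurs in $\x$.
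\end{lemma}

\begin{proof}
Let $(\x,\y)$ be a (strongly) positive extension of maximum length $k$. For $w\ge0$, let $K(\mathbf c,\mathbf c')$ be the total weight of the maps with $\phi\x=\mathbf c$ and $\phi\y=\mathbf c'$. Then $K$ has non-negative entries and $K+K^{\mathsf T}$ is positive semidefinite, so
\begin{equation}\label{eq:K}
K(\mathbf c,\mathbf c')^2\le4K(\mathbf c,\mathbf c)K(\mathbf c',\mathbf c').
\end{equation}
Let $w$ be the adjacency matrix of $H$. The identity map shows that $K(\x,\y)>0$. By~\eqref{eq:K}, there are endomorphisms $\phi,\psi$ of $H$ with $\phi\x=\phi\y=\x$ and $\psi\x=\psi\y=\y$. Consequently:
\begin{enumerate}[label=(\roman*)]
\item $x_i=y_j$ only if $i=j$;
\item $x_i$ is adjacent to $x_j$ if and only if $y_i$ is adjacent to $y_j$;
\item $x_i$ is not adjacent to $y_i$.
\end{enumerate}
We also have
\begin{enumerate}[label=(\roman*),start=4]
\item $\deg x_i=\deg y_i$.
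\end{enumerate}
To see this for $x_i\ne y_i$, give the edges at $x_i$ weight $\delta$ in the adjacency matrix and let $\delta\to0$. Then $K(\x,\y)\ge\delta^{\deg x_i}$ and $K(\y,\y)=O(1)$, while $K(\x,\x)=O(\delta^{\deg x_i+\deg y_i})$ by~(iii). So~\eqref{eq:K} gives $\deg y_i\le\deg x_i$, and the reverse inequality follows by symmetry.

Suppose that $x_i\ne y_i$ and that $x_i$ has a neighbour outside $\x$; say $i=1$. By~(ii) and~(iv), $y_1$ has a neighbour outside $\y$. We claim that
\begin{equation}\label{eq:grow}
\sum_{z\in N(x_1)}\ \sum_{z'\in N(y_1)}Q_{(\x,z),(\y,z')}(w,T)\ge0
\end{equation}
for every $T\colon I^{k+1}\to\mathbb R$ and every $w\ge0$, or every real $w$ in the strong case. By Lemma~\ref{lem:extract}, this contradicts the maximality of $k$.

To prove~\eqref{eq:grow}, let $0<\delta,\eta<1$ and add to $I$ new points $(c,c',\pm)$ for $c,c'\in I$. Extend $w$ to a symmetric matrix $\tilde w$, with zero entries between new points, by
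\[
\tilde w\big((c,c',\pm),c''\big)=\delta\,w(c,c'')\,(1\pm\eta\mathbf 1_{c''=c'})\qquad(c''\in I).
\]
For $c_2,\dots,c_k\in I$ put $\tilde T\big((c,c',\pm),c_2,\dots,c_k\big)=\pm T(c,c_2,\dots,c_k,c')$, and let $\tilde T$ vanish on all other tuples. A map contributes to $Q_{\x,\y}(\tilde w,\tilde T)$ only if it sends $x_1$ and $y_1$ to new points. If it sends a further vertex to a new point, its weight is zero or gains another factor $\delta$. Using~(i) and~(iii), we find that as $\delta\to0$,
\[
0\le\delta^{-2\deg x_1}Q_{\x,\y}(\tilde w,\tilde T)\longrightarrow\sum_{\phi\colon V(H)\to I}\Theta(\phi,\x)\,\Theta(\phi,\y)\,w(\phi),
\]
where
\begin{align*}
\Theta(\phi,\x)&=\sum_{c'\in I}T(\phi\x,c')\Big(\prod_{z\in N(x_1)}(1+\eta\mathbf 1_{\phi z=c'})-\prod_{z\in N(x_1)}(1-\eta\mathbf 1_{\phi z=c'})\Big)\\
&=2\eta\sum_{z\in N(x_1)}T(\phi\x,\phi z)+O(\eta^3),
\end{align*}
and likewise for $\y$. Dividing by $4\eta^2$ and letting $\eta\to0$ gives~\eqref{eq:grow}.

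Thus all neighbours of $L$ occur in $\x$. Symmetrically, all neighbours of $R=\{y_i:x_i\ne y_i\}$ occur in $\y$. By~(i), no vertex of $R$ occurs in $\x$, so $L$ and $R$ are disjoint and no edge joins them. By~(ii), the exchange is an automorphism.
\end{proof}

H\"older's inequality supplies positive pairs across every partition of the edge set.

\begin{lemma}\label{lem:seed}
Let $H$ be weakly norming and let $\emptyset\ne E_0\subsetneq E(H)$. Then there is a positive pair $((x,y),(x',y'))$ with $xy\in E_0$ and $x'y'\in E(H)\setminus E_0$. If $H$ is connected and seminorming, then the pair can be chosen strongly positive, and on all tests with $k=1$,
\begin{equation}\label{eq:codeg}
\sum_{y\ne y'}|N(y)\cap N(y')|\,Q_{y,y'}\ge0.
\end{equation}
\end{lemma}

\begin{proof}
Take a test with $k=2$ and $w\ge0$, and put $T^*(c,c')=T(c,c')+T(c',c)$. For edges $e,f$ let
\[
h_{ef}=\sum_\phi T^*(\phi e)\,T^*(\phi f)\,w(\phi).
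\]
This is the sum of the four forms $Q$ given by the orientations of $e$ and $f$. Fix $s\in\{\pm1\}^{E(H)}$. For small $\varepsilon$, apply~\eqref{eq:amgm} to the step kernels given by the entrywise products $w(1+\varepsilon s_eT^*)$, and average the inequalities for $\varepsilon$ and $-\varepsilon$. The constant terms agree and the odd terms cancel. Comparing the coefficients of $\varepsilon^2$ gives
\begin{equation}\label{eq:second}
\sum_{e\ne f}(1-s_es_f)\,h_{ef}\ge0.
\end{equation}
Taking $s=1$ on $E_0$ and $s=-1$ elsewhere, we get $\sum_{e\in E_0,\,f\notin E_0}h_{ef}\ge0$, and Lemma~\ref{lem:extract} applies.

Now let $H$ be connected and seminorming. It contains a path with two edges, so $\int d_W^2\le\|W\|_H^2$ by Lemma~\ref{lem:holder}. If $t(H,W)<0$ for some kernel $W$, we may perturb $W$ so that $d_W$ is not constant. Then $t(H,\cdot)$ vanishes at an interior point of the segment from $W$ to $1$. The degree function there is not constant, a contradiction. Hence $t(H,\cdot)\ge0$. It follows that~\eqref{eq:amgm} holds for all kernels and~\eqref{eq:second} for all tests, which gives a strongly positive pair.

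Finally, averaging~\eqref{eq:second} over $s$ gives $\sum_{e\ne f}h_{ef}\ge0$. Tensor this with the test $I=\{\pm1\}$, $w\equiv1$, $T(c,c')=c$. This removes all terms $Q_{(x,y),(x',y')}$ with $x\ne x'$ and multiplies the others by the same positive constant. Restricting to functions $T$ of the second coordinate gives~\eqref{eq:codeg}.
\end{proof}

We turn to the third stage. It is classical that groups generated by separating involutions tend to be Coxeter groups (see~\cite[Chapter~3]{Dav}). Here twins are an obstruction, and in their absence we argue spectrally. Note that a cut involution of a connected bipartite graph fixes a vertex, and so preserves both sides.

\begin{proposition}\label{prop:cox}
Let $H$ be connected, bipartite, twin-free, and edge-transitive under the group $\Gamma$ generated by its cut involutions. Then $\Gamma$ can be realised as a finite reflection group of which $H$ is a reflection graph. Every cut involution $\tau\ne1$ is a reflection, with $L$ and $R$ on the two sides of its mirror, and for no edge $xy$ does $\tau$ fix $N(x)\cup N(y)$ pointwise.
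\end{proposition}

\begin{proof}
We may assume that $H\ne K_2$. Let $\T$ be the set of cut involutions for which $H[L]$ is non-empty and connected. Every cut involution is a product of elements of $\T$, one for each component of $H[L]$. So $\T$ generates $\Gamma$.

For $\tau\in\T$, with parts $L_\tau,F_\tau,R_\tau$, let $\lambda_\tau$ be the spectral radius of $H[L_\tau]$. Define the \emph{root} $r_\tau\in\mathbb R^{V(H)}$ to be the positive unit Perron vector of $H[L_\tau]$, extended so that $\tau r_\tau=-r_\tau$. It is an eigenvector of the adjacency matrix of $H$ with eigenvalue $\lambda_\tau$. If $v$ is any eigenvector of $H$, then $v-\tau v$ vanishes on $F_\tau$, and on $L_\tau$ it satisfies the eigenvalue equation of $H[L_\tau]$. The Perron--Frobenius theorem now gives:
\begin{enumerate}
\item[(P)] $\tau$ acts trivially on the eigenspaces with eigenvalue above $\lambda_\tau$, and as the reflection along $r_\tau$ on the $\lambda_\tau$-eigenspace.
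\end{enumerate}
For each $\lambda\in\{\lambda_\tau:\tau\in\T\}$, let $\T_\lambda=\{\tau\in\T:\lambda_\tau\ge\lambda\}$, and let $\mathcal E_\lambda$ be the span of the roots of $\T_\lambda$. The set $\T_\lambda$ is closed under conjugation, so $\mathcal E_\lambda$ is $\Gamma$-invariant. We prove the following by downward induction on $\lambda$.
\begin{enumerate}
\item[$(1_\lambda)$] Each $\tau\in\T_\lambda$ acts on $\mathcal E_\lambda$ as the reflection along $r_\tau$, and the other elements of $\T$ act trivially.
\item[$(2_\lambda)$] Distinct elements of $\T_\lambda$ have non-proportional roots.
\end{enumerate}
For the largest $\lambda$, statement $(1_\lambda)$ follows from~(P).

\smallskip
\emph{$(1_\lambda)$ implies $(2_\lambda)$.} The image $G$ of $\Gamma$ in the orthogonal group of $\mathcal E_\lambda$ is a finite reflection group. By~(R1), all its reflections come from $\T_\lambda$. Let $p(x)$ be the orthogonal projection to $\mathcal E_\lambda$ of the indicator vector of a vertex $x$. The map $p$ is equivariant, and $\langle p(x),r_\tau\rangle=r_\tau(x)$ for $\tau\in\T_\lambda$. A \emph{fibre} is a level set of $p$ within one side of $H$. By~(R3), each element of $G$ that fixes $p(y)$ is induced by an element of $\Gamma$ that fixes the fibre of $y$ pointwise. With edge-transitivity, this shows that if two fibres $X,X'$ are both joined by edges to a fibre $Y$, then some element of $\Gamma$ fixes $Y$ pointwise and maps $X$ to $X'$.

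Let $\sigma,\tau\in\T_\lambda$ have proportional roots, and put $\alpha=\sigma\tau$. Then $\alpha$ preserves every fibre, and it fixes pointwise the fibre of any vertex of $F_\tau$. Suppose that $\alpha$ fixes a fibre $X$ pointwise, and let $y$ lie in a fibre $Y$ joined to $X$. Then $y$ and $\alpha y\in Y$ have the same neighbours in $X$. By the previous paragraph, they have the same neighbours in every fibre joined to $Y$. As $H$ is twin-free, $\alpha y=y$. Connectivity now gives $\alpha=1$.

\smallskip
\emph{$(1_\lambda)$ and $(2_\lambda)$ imply $(1_{\lambda'})$ for the next value $\lambda'$.} In view of~(P) and the orthogonality of distinct eigenspaces, it suffices to show that $\sigma r_\tau=r_\tau$ whenever $\sigma\in\T_\lambda$ and $\lambda_\tau=\lambda'$. By~(P) we have $\tau r_\sigma=r_\sigma$. So $\tau L_\sigma=L_\sigma$ and $\tau R_\sigma=R_\sigma$, and $(2_\lambda)$ gives $\tau\sigma\tau=\sigma$. Hence $\sigma\tau\sigma=\tau$ and $\sigma r_\tau=\pm r_\tau$. If the sign were negative, $r_\tau$ would vanish on $F_\sigma$, so the connected set $L_\tau$ would lie in, say, $L_\sigma$. Then $R_\tau=\sigma L_\tau\subseteq R_\sigma$, whereas $R_\tau=\tau L_\tau\subseteq L_\sigma$. This contradiction completes the induction.

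\smallskip
Now take the smallest $\lambda$, with $G$ and $p$ as above. Each reflection $s$ of $G$ has a unique lift $\hat s\in\T$. If $ss'$ has order $k$, then $(\hat s\hat s')^k\hat s$ is a conjugate of $\hat s$ or of $\hat s'$. It therefore lies in $\T$, and it induces $s$, so it equals $\hat s$. Thus $(\hat s\hat s')^k=1$. By~(R4), lifting the simple reflections defines a homomorphism $G\to\Gamma$ that is a right inverse to the projection. By~(R1) its image contains $\T$, so $\Gamma\cong G$.

It follows that each vertex $x$ has the same stabiliser as $p(x)$. For an edge $xy$, no mirror strictly separates $p(x)$ from $p(y)$. So these points lie in a common closed chamber, which we take to be fundamental. By~(R3) and edge-transitivity, $H$ is the reflection graph defined by the simple reflections fixing $x$ and those fixing $y$.

Since $H$ is connected, $\Gamma$ is generated by the reflections that fix $x$ or $y$. Let $\mathcal E'$ be the span of $p(N(x)\cup N(y))$. A reflection fixing both $x$ and $y$ preserves $\mathcal E'$. A reflection $\sigma$ that fixes $x$ and moves $y$ has its root proportional to $p(y)-p(\sigma y)\in\mathcal E'$, so it also preserves $\mathcal E'$, and symmetrically. Thus $\mathcal E'$ is invariant and contains $p(V(H))$. No root is orthogonal to $p(V(H))$, so no element of $\T$ fixes $N(x)\cup N(y)$ pointwise.

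Finally, suppose that a cut involution has two distinct factors $\sigma,\tau\in\T$. As $H$ is twin-free, $L_\sigma$ is not a single vertex, so it contains an edge $xy$. Then $\tau$ fixes $N(x)\cup N(y)$ pointwise, which is impossible. Hence every cut involution other than $1$ lies in $\T$.
\end{proof}

It remains to put the twins back. Let $H$ be connected and bipartite with sides $A,B$, and edge-transitive under the group generated by its cut involutions. The twin classes in $A$ have a common size $a$, and those in $B$ a common size $b$. Identifying twins gives a connected twin-free graph $H_0$.

Each cut involution $\tau$ of $H$ induces a cut involution $\bar\tau$ of $H_0$, whose parts $\bar L$ and $\bar R$ consist of the classes contained in $L$ and in $R$. Indeed, any other class either meets $F$, or meets both $L$ and $R$ and so has its neighbourhood inside $F$. In both cases it is $\tau$-invariant. Hence Proposition~\ref{prop:cox} applies to $H_0$.

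\begin{proof}[Proof of Theorem~\ref{thm:class}(a)]
Let $H$ be connected and weakly norming, and let $E_0$ be an edge orbit of the group generated by its cut involutions. If $E_0\ne E(H)$, then Lemmas~\ref{lem:seed} and~\ref{lem:extend} give a cut involution that moves an edge out of $E_0$, which is absurd. So this group is edge-transitive.

Next, let $H$ be any connected bipartite graph with this transitivity property. Then $H_0$ is a reflection graph, given by groups $G\ge G_1,G_2$. Hence $H$ is the reflection graph of $G\times\Sym(a)\times\Sym(b)$ given by the subgroups
\[
G_1\times\Sym(a-1)\times\Sym(b)\quad\text{and}\quad G_2\times\Sym(a)\times\Sym(b-1).
\]
Reflection graphs are weakly norming by~\cite[Theorem~1.2]{CL}, so the three conditions are equivalent for connected graphs.

A general weakly norming graph consists of $k$ copies of a connected one~\cite[Theorem~1.2]{GHL}. If the component is given by $G\ge G_1,G_2$, then the union is given by $G\times\Sym(k)$ and the subgroups $G_i\times\Sym(k-1)$.
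\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}(b)]
The case $H=K_2$ is trivial, so we exclude it. In both directions, the description of $H$ in terms of $H_0$, $a$ and $b$ is available; for seminorming $H$ this is by part~(a). Let $\Gamma'$ be the group generated by the maps $\bar\sigma$ for stable $\sigma$.

If $b$ is even, number the vertices of each twin class in $B$ from $1$ to $b$. Applying one fixed-point-free involution of $\{1,\dots,b\}$ to all these classes gives a stable involution of $H$. The same holds for $A$ if $a$ is even. We call these \emph{twin involutions}.

\smallskip
\emph{Sufficiency.} A cut involution has two \emph{folds}, each acting as the involution on one of $L,R$ and as the identity elsewhere. By Proposition~\ref{prop:cox} and~(R1), $\Gamma'$ is a reflection group whose reflections are the non-trivial maps $\bar\sigma$. It is transitive on $E(H_0)$. By Lemma~\ref{lem:fold}, a composition of folds of stable involutions maps $E(H)$ into the copy of $K_{a,b}$ above one edge of $H_0$. Any two twins can be merged by a fold of a twin involution. So there are folds $\pi_1,\dots,\pi_k$ of stable involutions such that $\pi_1\circ\dots\circ\pi_k$ is constant on $E(H)$.

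We finish with the Cauchy--Schwarz argument of~\cite{CL}. Given kernels $W_e$, choose $\uu$ maximising $|t(H,\uu)|$ among all families with entries in $\{W_e:e\in E(H)\}$. For the two folds $\pi,\pi'$ of a stable involution, $t(H,\uu)^2\le t(H,\uu\circ\pi)\,t(H,\uu\circ\pi')$. So $\uu\circ\pi$ is again a maximiser. Applying $\pi_1,\dots,\pi_k$ in turn, we reach a constant maximiser, whence $|t(H,\ww)|\le\max_e|t(H,W_e)|$. Rescaling each $W_e$ by $(\|W_e\|_H+\varepsilon)^{-1}$ and letting $\varepsilon\to0$ gives the second inequality of Lemma~\ref{lem:holder}.

\smallskip
\emph{A matrix that counts twins.} For necessity we use the following construction twice. Let $Z$ be a set of size $d\ge1$, let $\theta<0$, and choose $\kappa>1$ with $1-\kappa^d=\theta$. Let $I$ consist of $Z$ and of $n$ copies of each $\xi\in\{\pm1\}^Z$ with $\prod_z\xi_z=-1$. Put $w(z,\xi)=w(\xi,z)=1+\kappa\xi_z$, and let all other entries be $1$. The average over $\xi$ of $\prod_{z\in Z'}w(z,\xi)$ is $1$ for $Z'\subsetneq Z$, and $\theta$ for $Z'=Z$.

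Let $y$ be a vertex of degree $d$, and let $H'$ be an induced subgraph of $H$ containing $N(y)$. Fix a bijection $N(y)\to Z$. As $n\to\infty$, the total weight of its extensions to $H'$ is
\begin{equation}\label{eq:theta}
(\theta^j+o(1))\,|I|^{v(H')-d},
\end{equation}
where $j$ is the number of vertices of $H'$ in the twin class of $y$. Indeed, maps sending further vertices into $Z$ are negligible. Also $H$ is biregular, so the vertices adjacent to all of $N(y)$ are exactly those in the twin class of $y$.

\smallskip
\emph{Necessity of the parity condition.} Let $H$ be seminorming, and suppose that $b\ge3$ is odd. Let $d$ be the degree of the vertices in $B$. Add to $I$ a point $\alpha^*$ for each $\alpha\in\{\pm1\}^Z$, with $w(\alpha^*,z)=\delta\alpha_z$ for $z\in Z$ and all its other entries zero. Put $T(\alpha^*)=\prod_z\alpha_z$, and $T=0$ on $I$.

In a term $Q_{y,y'}$ of~\eqref{eq:codeg}, the vertices $y,y'$ are non-adjacent, so we may sum over their images separately. The sum over the image of $y$ is $O(\delta^{\deg y})$. It vanishes unless $\phi(N(y))=Z$, and it equals $(2\delta)^d$ if $\phi$ maps $N(y)$ bijectively onto $Z$. Divide~\eqref{eq:codeg} by $(2\delta)^{2d}$ and let $\delta\to0$. What remains of $Q_{y,y'}$ is the total weight of the maps from $H-y-y'$ to $I$ that send both $N(y)$ and $N(y')$ bijectively onto $Z$. This is $O(|I|^{v(H)-3-d})$ unless $y$ and $y'$ are twins of degree $d$.

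Letting $n\to\infty$ and using~\eqref{eq:theta}, we obtain
\[
c_A\theta^{a-2}+c_B\theta^{b-2}\ge0\qquad\text{for all }\theta<0,
\]
where $c_A\ge0$ and $c_B>0$ do not depend on $\theta$. This fails as $\theta\to-\infty$ if $b\ge a$, and as $\theta\to0$ if $b<a$. So $b$ is one or even, and likewise $a$.

\smallskip
\emph{Necessity of transitivity.} The twin involutions generate a group that is transitive on the edges above each edge of $H_0$. So it suffices to show that $\Gamma'$ is transitive on $E(H_0)$. Suppose not, and let $E_0$ consist of the edges of $H$ above one orbit. Lemmas~\ref{lem:seed} and~\ref{lem:extend} give a strongly positive pair $(\x,\y)$ whose cut involution $\tau$ has $\bar\tau\notin\Gamma'$.

Let $\partial\subseteq F$ consist of the fixed vertices with a neighbour in $L$. All vertices of $L\cup\partial$ occur in $\x$. We have
\[
0\le Q_{\x,\y}(w,T)=\sum_{\phi\colon F\to I}g(\phi)^2\prod_{uv\in E(H[F])}w(\phi u,\phi v),
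\]
where $g(\phi)$ is the sum, over extensions of $\phi$ to $L$, of $T(\phi\x)$ times the weights of the edges meeting $L$. If $w$ has no zero entries, we can choose $T$ so that $g$ is any prescribed function of $\phi|_\partial$. Hence, for every such $w$, the extensions to $H[F]$ of any map defined on a subset of $\partial$ have non-negative total weight.

It follows that $\partial$ is independent. Otherwise, map the ends of an edge in $\partial$ to two points joined by weight $-1$, in a large matrix whose other entries are $1$. The set $F\setminus\partial$ is independent too. Indeed, for an edge $xy$ inside it, $\tau$ would fix $N(x)\cup N(y)$ pointwise, contrary to Proposition~\ref{prop:cox} applied to $\bar\tau\ne1$.

Thus every $y\in F\setminus\partial$ has $N(y)\subseteq\partial$. By~\eqref{eq:theta} with $H'=H[F]$, the twin class of $y$ has an even number of vertices in $F$, and these all lie in $F\setminus\partial$. Pair up the vertices of $F\setminus\partial$ within their twin classes, and compose $\tau$ with the involution exchanging each pair. The result is a cut involution with fixed set $\partial$. It is stable and induces $\bar\tau$, contradicting $\bar\tau\notin\Gamma'$.

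\smallskip
Lastly, if $H$ is a star, then $\|W\|_H=0$ whenever $d_W\equiv0$. Any other connected seminorming graph has minimum degree at least two and so contains an even cycle $C$. By Lemma~\ref{lem:holder}, $0<t(C,W)\le\|W\|_H^{e(C)}$ for every $W\ne0$.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

The parity condition in Theorem~\ref{thm:class}(b) cannot be dropped. Replace each edge of a triangle by a bundle of three paths of length two. Exchange two branch vertices, and exchange the two bundles joining them to the third by any bijection. These maps are stable involutions, and they generate an edge-transitive group. But there are twin classes of size three, so the graph is not seminorming. This disproves the `if' half of the norming case of~\cite[Conjecture~6.3]{CL}.

Conlon conjectured that every norming graph is a stable reflection graph, that is, one with $S_1\cap S_2=\emptyset$; see~\cite[Conjecture~1.4]{LSid}. This also fails. Replace each edge of $K_5$ by two paths of length two. A transposition of branch vertices extends to a stable involution, which swaps the twins in the three bundles between the other branch vertices. So this graph is norming by Theorem~\ref{thm:class}(b). If it were a reflection graph with $S_1\cap S_2=\emptyset$, the group $G$ would have order $40$, the number of edges. However, if $u\in L$ and $v\in R$ are branch vertices, their common neighbours are fixed, so $v=\tau u$. Thus each cut involution acts on the branch vertices as a transposition or trivially. Being transitive on them, $G$ would induce all of $\Sym(5)$, which has order $120$.

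\medskip

Theorem~\ref{thm:class} gives a finite test for each of the three norming properties. It also shows that every norming graph has a stable involution, which confirms the positive graph conjecture~\cite{ACHLL} for norming graphs. A connected step forcing graph is weakly norming~\cite{DGHRR}, and stars are not step forcing. So by Corollary~\ref{cor:step}, the connected step forcing graphs are exactly the connected reflection graphs other than stars.

\medskip

We have not determined the best exponent in Theorem~\ref{thm:moduli}(c). For connected $H$ it is at least $e(H)$, as one sees from kernels supported on two disjoint diagonal blocks. For norming $H$, Hatami's estimate of the modulus of convexity~\cite[Theorem~2.16]{Hat} shows that $q=e(H)$ is admissible. We do not know whether this is so for every connected reflection graph with a cycle.

\begin{thebibliography}{99}

\bibitem{ACHLL} O.~Antol\'in Camarena, E.~Cs\'oka, T.~Hubai, G.~Lippner and L.~Lov\'asz, \emph{Positive graphs}, European J. Combin. 52 (2016); arXiv:1205.6510.

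\bibitem{CGW} F.~R.~K. Chung, R.~L. Graham and R.~M. Wilson, \emph{Quasi-random graphs}, Combinatorica 9 (1989), 345--362.

\bibitem{CL} D.~Conlon and J.~Lee, \emph{Finite reflection groups and graph norms}, Adv. Math. 315 (2017), 130--165.

\bibitem{Dav} M.~W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{DGHRR} M.~Dole\v zal, J.~Greb\'ik, J.~Hladk\'y, I.~Rocha and V.~Rozho\v n, \emph{Cut distance identifying graphon parameters over weak* limits}, J. Combin. Theory Ser. A 189 (2022); arXiv:1809.03797.

\bibitem{GHL} F.~Garbe, J.~Hladk\'y and J.~Lee, \emph{Two remarks on graph norms}, Discrete Comput. Geom. 67 (2022); arXiv:1909.10987.

\bibitem{Hat} H.~Hatami, \emph{Graph norms and Sidorenko's conjecture}, Israel J. Math. 175 (2010), 125--150.

\bibitem{Hum} J.~E. Humphreys, \emph{Reflection groups and Coxeter groups}, Cambridge University Press, 1990.

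\bibitem{KMPW} D.~Kr\'al', T.~Martins, P.~P. Pach and M.~Wrochna, \emph{The step Sidorenko property and non-norming edge-transitive graphs}, J. Combin. Theory Ser. A 162 (2019), 34--54.

\bibitem{LSch} J.~Lee and B.~Sch\"ulke, \emph{Convex graphon parameters and graph norms}, Israel J. Math. 242 (2021); arXiv:1910.08454.

\bibitem{LSid} J.~Lee and A.~Sidorenko, \emph{On graph norms for complex-valued functions}, J. London Math. Soc. 106 (2022); arXiv:2101.12145.

\bibitem{Lov} L.~Lov\'asz, \emph{Large networks and graph limits}, Amer. Math. Soc. Colloq. Publ. 60, 2012.

\bibitem{Sid} A.~Sidorenko, \emph{Weakly norming graphs are edge-transitive}, Combinatorica 40 (2020); arXiv:2003.13598.

\end{thebibliography}

\end{document}
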